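# Tight Inapproximability of Arbitrage-Free Data Pricing and Envy-Free Pricing

Claude

*Autonomous unpublished manuscript*

**Abstract.** A data seller can always offer everything at one price. With $m$ buyers of equal mass, this loses a factor of at most $1+\ln m$ in revenue. We prove that, unless P = NP, no polynomial-time algorithm for arbitrage-free pricing improves this guarantee by more than a constant factor. This holds for query pricing, and for selling arbitrary experiments to Bayesian decision makers with only two actions. For explicit instances, only APX-hardness was known.

The method also settles the approximability of unit-demand and single-minded envy-free pricing with unlimited supply. Both are NP-hard to approximate within $(1-\varepsilon)\ln m$, which is optimal including the leading constant. Finally, we prove that Unique Coverage is NP-hard to approximate within $\Omega(\log m)$, which is optimal up to a constant.

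## 1. Introduction

### 1.1 The problems

A *set market* has a finite ground set $G$ and $m$ buyers. Buyer $b$ has a nonempty set $S_b\subseteq G$, a value $v_b>0$ and a positive mass. Supply is unlimited, and revenue is the mass-weighted sum of payments. Masses are equal unless stated otherwise, and buyers may be identical. We write $V=\max_b v_b/\min_b v_b$, and $H_m$ for the $m$-th harmonic number.

In the following three problems, a buyer pays the price she faces if it is at most $v_b$, and otherwise pays nothing.

- **Unit-demand pricing** [1, 17]. The seller chooses item prices $p_g\ge0$. Buyer $b$ faces $\min_{g\in S_b}p_g$.
- **Single-minded pricing** [17]. The seller chooses item prices $p_g\ge 0$. Buyer $b$ faces $\sum_{g\in S_b}p_g$.
- **Query pricing** [11]. The seller chooses a monotone subadditive function $p:2^G\to\mathbb R_{\ge0}$. Buyer $b$ faces $p(S_b)$.

Monotonicity and subadditivity characterize arbitrage-free query prices [13]. Query pricing is also the multi-envy-free pricing problem of [16], and the threshold-utility problem of [20] for subset queries.

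The fourth problem is **arbitrage-free information selling**, introduced by Wu, Jin, Fu, Liu and Ren [20] on top of the model of [4]. The input lists a finite state space, a common prior, and $m$ buyer types. Each type has a payoff in $[0,1]$ for every state and action.

An *experiment* is a random signal whose law depends on the state. Its value to a buyer is the resulting increase in her optimal expected payoff. The seller assigns each type an experiment and a nonnegative price. A buyer may purchase any finite multiset of these experiments, and the signals are independent given the state. The menu is *arbitrage-free* if no type strictly prefers such a bundle, possibly empty, to her assigned purchase. In this problem $v_b$ denotes the value of complete information to $b$.

### 1.2 Previous results

**Arbitrage-free pricing.** If buyers cannot combine purchases, both query pricing [16] and information selling [6] are solvable in polynomial time.

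When they can, one price for everything is an $H_m$-approximation for equal masses (see [11]). For arbitrary masses it is a $\min\{m,1+\ln V\}$-approximation, and this analysis is tight [20]. For general algorithms on explicit instances, the known lower bound was APX-hardness [16, 20], so a constant-factor approximation remained possible. Wu et al. exclude constant factors only for succinctly described, exponentially large state spaces.

**Item pricing.** Logarithmic approximations date to [1, 17]; see also [12]. Following [14, 5], Chalermsook, Chuzhoy, Kannan and Khanna [8] proved $\log^{1-\varepsilon}m$ hardness for both problems, assuming that NP has no quasi-polynomial-time algorithms. Nearly tight bounds in terms of set size and the number of items appear in [10].

**Unique Coverage.** Given a list of $m$ sets, the task is to choose $X$ meeting as many of them as possible in exactly one element. Demaine, Feige, Hajiaghayi and Salavatipour [14] linked this problem to envy-free pricing and gave an $O(\log m)$-approximation. They obtained a matching lower bound under a special hypothesis on balanced bipartite independent sets. Guruswami and Lee [18] proved $\log^{1-\varepsilon}m$ hardness unless NP has quasi-polynomial-time algorithms, and $\Omega(\log k)$ NP-hardness for sets of constant size $k$.

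### 1.3 New results

All our reductions are deterministic, run in polynomial time, and produce explicit instances. Throughout, $\varepsilon>0$ is an arbitrarily small constant.

**Theorem 1.** There is a constant $c>0$ with the following property. For query pricing, and for arbitrage-free information selling with two actions, it is NP-hard to approximate the optimal revenue within each of these factors:

- **(a)** $c\ln m$, with equal masses;
- **(b)** $c\ln V$, for every sufficiently large fixed bound $V$ on the value ratio;
- **(c)** $m^{1-\varepsilon}$, with arbitrary masses.

Thus no efficient algorithm substantially improves any of the three guarantees of a single price.

**Theorem 2.** Unit-demand pricing and single-minded pricing are NP-hard to approximate within $(1-\varepsilon)\ln m$. For every fixed integer $V\ge2$, unit-demand pricing with value ratio $V$ is NP-hard to approximate within $(1-\varepsilon)(1+\ln V)$.

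These thresholds are exact. For unit-demand buyers, one price achieves $\min\{H_m,1+\ln V\}$ [1, 3]. For single-minded buyers, the linear-programming method of [12] achieves $\ln m+3$, as we verify in Section 3.4.

**Theorem 3.** For some constant $c>0$, Unique Coverage is NP-hard to approximate within $c\ln m$.

### 1.4 The method

From Label Cover we build two random sets $B$ and $C$. In the satisfiable case, some set $X^*$ always meets $B$ and almost never meets $C$. In the unsatisfiable case, every set that meets $B$ with noticeable probability almost always meets $C$.

We take one copy of the ground set for each value level. A buyer wants $B$ in her own copy and *the same* set $C$ in all copies on one side of it. This compares every pair of levels while keeping the instance size polynomial in the number of levels.

Arbitrage needs a second idea. Covering one product by $K$ others bounds its price only up to a factor $K$, and smaller errors require larger $K$. We therefore combine gadgets for all error scales into one gadget of polynomial size. The resulting losses form a convergent series.

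## 2. The basic gadget

A *projection game* consists of a bipartite multigraph with edge set $E$, an alphabet $\Sigma$, and a set of accepted label pairs for each edge. On each edge, a left label is accepted with at most one right label. The *value* of the game is the largest fraction of edges accepted under a labeling of the vertices. We use two published theorems.

**Moshkovitz–Raz [19].** There is an absolute integer $\kappa\ge1$ with the following property. A 3CNF formula $\varphi$ of size $n$ and an error $\rho\le1/2$, which may depend on $n$, can be mapped to a projection game with $(n/\rho)^{O(1)}$ edges and $\log_2|\Sigma|\le\rho^{-\kappa}$. The time is polynomial in $n$, $1/\rho$ and $|\Sigma|$. The value is $1$ if $\varphi$ is satisfiable and at most $\rho$ otherwise.

**Dinur–Steurer [15].** If a projection game has value at most $\rho$, its $k$-fold parallel repetition has value at most $(4\rho)^{k/4}$.

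Given $\delta\le 1/2$, take $\rho=\delta^{1/(2\kappa)}/8$ and $k=56\kappa$. The repeated game satisfies

$$
|E|=(n/\delta)^{O(1)},\qquad \log|\Sigma|=O(\delta^{-1/2}). \tag{1}
$$

Its value is $1$ if $\varphi$ is satisfiable, and at most $\delta^72^{-14\kappa}<\delta^7/32$ otherwise. We may assume that every edge accepts some pair, since otherwise $\varphi$ is known to be unsatisfiable.

The next lemma is a distributional version of the connection between Label Cover and Red-Blue Set Cover (see [7]). Its soundness uses the standard random-labeling argument.

**Lemma 4.** Let $1/\delta\ge2$ be an integer with $1/\delta=O(\log n)$. From $\varphi$ one can construct in polynomial time:

- a set $I$, partitioned into nonempty *blocks* $(B_e)_{e\in E}$ of size at most $K=2^{O(\delta^{-1/2})}$;
- a list $(C_r)_{r\in R}$ of subsets of $I$.

For a uniformly random block $B$ and an independent uniformly random member $C$ of the list, the following hold.

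**(Y)** If $\varphi$ is satisfiable, some $X^*\subseteq I$ has exactly one element in each block and satisfies $\Pr[C\cap X^*\ne\emptyset]\le\delta$.

**(N)** If $\varphi$ is unsatisfiable, every $X\subseteq I$ with $\Pr[B\cap X\ne\emptyset]>\delta$ satisfies $\Pr[C\cap X=\emptyset]\le\delta$.

For large $n$, the numbers $|I|$, $|E|$, $|R|$ and $K/\delta$ are $n^{O(1)}$ with an absolute exponent.

*Proof.* Take the game in (1). Let $B_e$ consist of the triples $(e,\sigma,\sigma')$ such that $e$ accepts $(\sigma,\sigma')$. Put $I=\bigcup_eB_e$ and $K=|\Sigma|$. If $e=(u,w)$, we say that this triple *uses* the vertex-label pairs $(u,\sigma)$ and $(w,\sigma')$.

Choose a power of two $Q$ with $2|E|/\delta\le Q<4|E|/\delta$. Let $(\chi_r)_{r\in R}$ be a pairwise independent family of uniform hash functions from vertex-label pairs to $\{1,\dots,Q\}$. Truncated affine maps over a field of characteristic two give such a family of polynomial size.

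Call $(u,\sigma)$ *marked* by $r$ if $\chi_r(u,\sigma)\le\deg(u)$. Let $C_r$ be the set of triples that use a marked pair.

For (Y), let $X^*$ consist of the triples chosen by a satisfying labeling. It uses at most one label at each vertex, so

$$
\Pr[C\cap X^*\neq\emptyset]\le\sum_u\frac{\deg(u)}Q=\frac{2|E|}Q\le\delta .
$$

For (N), let $T_u$ be the set of labels that $X$ uses at $u$. The number of marked pairs used by $X$ has mean

$$
\mu=\sum_u\deg(u)|T_u|/Q
$$

and variance at most $\mu$. By Chebyshev's inequality, $\Pr[C\cap X=\emptyset]\le1/\mu$. It suffices to show that $\mu\ge1/\delta$.

Suppose not. Then the average of $|T_u|+|T_w|$ over edges $(u,w)$ is $Q\mu/|E|<4/\delta^2$. At most a $\delta/2$ fraction of edges have $|T_u|+|T_w|>8/\delta^3$. Hence more than a $\delta/2$ fraction satisfy both $B_e\cap X\ne\emptyset$ and $|T_u||T_w|\le16/\delta^6$.

Label each vertex $u$ independently and uniformly from $T_u$, or arbitrarily if $T_u$ is empty. Each of these edges is accepted with probability at least $\delta^6/16$. The game then has value at least $\delta^7/32$, a contradiction. ∎

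**Corollary 5.** Suppose $\varphi$ is unsatisfiable, and let $f:I\to\mathbb R$. With probability at least $1-2\delta$, some $y\in C$ has $f(y)\ge\max_Bf$.

*Proof.* Let $z$ be the largest value of $f$ for which $\{f\ge z\}$ meets more than a $\delta$ fraction of the blocks. Then $\Pr[\max_Bf>z]\le\delta$. By (N), $C$ misses $\{f\ge z\}$ with probability at most $\delta$. ∎

## 3. Item pricing: proof of Theorem 2

There are $L$ levels with equally many buyers. Buyers at level $t$ have value $v_t\le1/t$. Put $\beta=\sum_tv_t$; our choices will have $\beta\ge1$. We divide revenue by the number of buyers per level, so total surplus is $\beta$.

**Lemma 6.** Let $P_1,\dots,P_L\ge0$ and $q_1\le\dots\le q_{L+1}$ be random variables. Suppose that $\Pr[q_t\le P_t\le q_{t+1}]\ge1-3\delta$ for every $t$. Then

$$
\mathbb E\sum_tP_t\,\mathbf 1[P_t\le v_t]\le1+3\delta\beta .
$$

*Proof.* Call $t$ *good* if $q_t\le P_t\le q_{t+1}$. The other levels contribute at most $3\delta\beta$ in expectation.

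Along the good levels, $P_t$ is nondecreasing. If $k$ is the last good level with $P_k\le v_k$, then at most $k$ good levels contribute. Each contributes at most $P_k\le1/k$. ∎

### 3.1 Unit-demand buyers

The items are $I\times[L]$. For every $(t,e,r)$ there is a buyer at level $t$ with set

$$
(B_e\times\{t\})\ \cup\ (C_r\times\{t+1,\dots,L\}).
$$

*Satisfiable case.* Price $(x,t)$ at $v_t$ for $x\in X^*$, and price all other items at $2$. Every buyer with $C_r\cap X^*=\emptyset$ pays her value. The revenue is at least $(1-\delta)\beta$.

*Unsatisfiable case.* Fix any prices. Draw $(B,C)$ once, which selects one buyer at each level, and let $P_t$ be the price faced by the buyer at level $t$. Let $q_t$ be the lowest price in $C\times\{t,\dots,L\}$, with $\min\emptyset=\infty$. The sequence $q_t$ is nondecreasing, and $P_t\le q_{t+1}$.

Apply Corollary 5 to $f(y)=-p_{(y,t)}$. With probability at least $1-2\delta$, the cheapest item of $C\times\{t\}$ costs no more than the cheapest item of $B\times\{t\}$. In that event $P_t\ge q_t$. By Lemma 6, the revenue is at most $1+3\delta\beta$.

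### 3.2 Single-minded buyers

Put $M=K/\delta$. The items are $I\times[M]\times[L]$. For every $(t,e,r)$ and $a\in[M]$ there is a buyer at level $t$ with set

$$
(B_e\times\{a\}\times\{t\})\ \cup\ (C_r\times[M]\times\{1,\dots,t-1\}).
$$

*Satisfiable case.* Price $(x,a,t)$ at $v_t$ for $x\in X^*$, and make all other items free. Each block contains exactly one element of $X^*$. So every buyer with $C_r\cap X^*=\emptyset$ pays her value, and the revenue is at least $(1-\delta)\beta$.

*Unsatisfiable case.* Fix any prices, and write $p(S)$ for the total price of $S$. Draw $(B,a,C)$ once, and put

$$
q_t=p(C\times[M]\times\{1,\dots,t-1\}).
$$

This sequence is nondecreasing. The buyer at level $t$ faces $P_t=q_t+p(B\times\{a\}\times\{t\})$.

Fix $t$ and let $f(y)=p(\{y\}\times[M]\times\{t\})$. For each block $B$,

$$
\sum_{a\in[M]}p(B\times\{a\}\times\{t\})\le K\max_Bf .
$$

Thus at most $K=\delta M$ terms of this sum exceed $\max_Bf$. Combining this with Corollary 5, with probability at least $1-3\delta$ we have

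$$
p(B\times\{a\}\times\{t\})\le\max_Bf\le\sum_{y\in C}f(y)=q_{t+1}-q_t .
$$

By Lemma 6, the revenue is again at most $1+3\delta\beta$.

### 3.3 Parameters

Take $1/\delta=\lceil8\beta/\varepsilon\rceil$. In both constructions the gap is at least

$$
\frac{(1-\delta)\beta}{1+3\delta\beta}\ge(1-4\delta\beta)\beta\ge(1-\varepsilon/2)\beta .
$$

For the bound in $m$, take $v_t=1/t$ and $L=n^d$ for a constant integer $d$. Then $\beta=H_L=O(\log n)$, so Lemma 4 applies. The numbers of buyers and items are at most $Ln^{c_1}$, where $c_1$ does not depend on $d$. For $d\ge2c_1/\varepsilon$,

$$
\beta>\ln L\ge(1-\varepsilon/2)\ln m .
$$

For fixed $V$, take $L=VT$ and $v_t=1/\max\{t,T\}$ for a large constant integer $T$. The value ratio is $V$, and $\beta=1+H_{VT}-H_T$ tends to $1+\ln V$ as $T$ grows. This proves Theorem 2. ∎

### 3.4 The matching algorithm for single-minded buyers

We use the method of Cheung and Swamy [12] and track the leading constant. Let

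$$
\Phi(k)=\max\Big\{\sum_bv_bx_b:\ 0\le x_b\le1,\quad \sum_{b:\,g\in S_b}x_b\le k\ \text{ for all } g\Big\}.
$$

For each $k=i/2$ with $1\le i<2m$, use optimal dual variables of the item constraints as prices $p_g$. Let $\mathrm{Rev}$ be the best revenue obtained.

By complementary slackness, every buyer with $x_b>0$ in an optimal solution can afford her set, and

$$
\mathrm{Rev}\ge\sum_bx_b\,p(S_b)=k\sum_gp_g .
$$

Weak duality gives

$$
\Phi(k+\tfrac12)-\Phi(k)\le\tfrac12\sum_gp_g\le\mathrm{Rev}/i.
$$

Since the sets are nonempty, $\Phi(1)\ge2\Phi(\tfrac12)$. The case $i=1$ therefore gives $\Phi(\tfrac12)\le\mathrm{Rev}$. Summing,

$$
\sum_bv_b=\Phi(m)\le(1+H_{2m-1})\,\mathrm{Rev}\le(\ln m+3)\,\mathrm{Rev}.
$$

## 4. Arbitrage-free pricing: proof of Theorem 1

### 4.1 From sets to decision problems

We associate a two-action information-selling instance with each set market. The use of a distinguished state follows [20].

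The state space is $\Omega=G\cup\{0\}$, with the uniform prior. Put $\Lambda=\max_bv_b$. The action *pass* pays $0$. For buyer $b$, the action *act* pays $v_b$ in state $0$, pays $-\Lambda$ in the states of $S_b$, and pays $0$ elsewhere. The map $u\mapsto(u+\Lambda)/(2\Lambda)$ places these payoffs in $[0,1]$ and scales all values equally, so we work with the unnormalized payoffs.

Without information, passing is optimal. Measuring money in units of $1/|\Omega|$, the value of an experiment to $b$ is

$$
\max_\psi\Big(v_b\Pr\nolimits_0[\psi]-\Lambda\sum_{\omega\in S_b}\Pr\nolimits_\omega[\psi]\Big). \tag{2}
$$

Here $\psi$ is the set of signals on which she acts, and $\Pr_\omega$ is the law of the signal in state $\omega$. Complete information has value $v_b$.

Call a set $A$ of buyers *separated* if every $b\in A$ has a *witness*: an element of $S_b$ that lies in no $S_a$ with $a\in A$ and $v_a<v_b$.

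**Lemma 7.** The following hold both for query pricing and for the associated information-selling instance.

**(i)** If $A$ is separated, some feasible solution makes every $b\in A$ pay $v_b$.

**(ii)** In every feasible solution, the payments satisfy $0\le\pi_b\le v_b$. Moreover, suppose $S_b\subseteq\bigcup_{a\in D}S_a$, where every $a\in D$ has $\pi_a>0$ and $v_a\le v_b$. Then

$$
\frac{\pi_b}{v_b}\le3\sum_{a\in D}\sqrt{\frac{v_a}{v_b}} . \tag{3}
$$

*Proof for query pricing.* For (i), put

$$
p_g=\min\big(\{v_a:a\in A,\ g\in S_a\}\cup\{\Lambda\}\big),\qquad p(S)=\max_{g\in S}p_g,\qquad p(\emptyset)=0.
$$

This function is monotone and subadditive. For $b\in A$, every $g\in S_b$ has $p_g\le v_b$, with equality at the witness.

For (ii), monotonicity and subadditivity give

$$
\pi_b\le p(S_b)\le\sum_{a\in D}p(S_a)\le\sum_{a\in D}v_a\le\sum_{a\in D}\sqrt{v_av_b}.
$$

*Proof for information selling.* For (i), offer the deterministic signal $\mathbf 1[\omega\in S_a]$ at price $v_a$, for each $a\in A$.

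Fix $b\in A$. A bundle costing less than $v_b$ produces the same signal in state $0$ and at her witness. By (2), its value to her is zero. A bundle costing at least $v_b$ gives her nonpositive utility. Her own experiment gives her utility zero, so it is optimal.

Assign each remaining type an optimal bundle, sold as one experiment at its total price. This creates no new deviations, as in the revelation principle of [20].

For (ii), individual rationality gives $\pi_b\le v_b$. For $a\in D$, let $\psi_a$ be her optimal rule for her assigned experiment, and put $x_a=\Pr_0[\psi_a]$. Individual rationality for $a$ says

$$
\pi_a+\Lambda\sum_{\omega\in S_a}\Pr\nolimits_\omega[\psi_a]\le v_ax_a . \tag{4}
$$

In particular $x_a>0$. Put $z_a=\sqrt{v_b/v_a}\ge1$ and $k_a=\lceil z_a/x_a\rceil\le2z_a/x_a$.

Let $b$ buy $k_a$ copies of $a$'s experiment for every $a\in D$. She acts if, for every $a$, at least one copy gives a signal in $\psi_a$. In state $0$, she fails to act with probability at most $\sum_ae^{-z_a}\le\sum_a1/z_a$. In a state $\omega\in S_a$, she acts with probability at most $k_a\Pr_\omega[\psi_a]$.

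The sets $S_a$ cover $S_b$. By (4), her net utility is therefore at least

$$
v_b-\sum_a\frac{v_b}{z_a}-\sum_ak_av_ax_a\ \ge\ v_b-3\sum_a\sqrt{v_av_b}.
$$

Her assigned purchase gives at most $v_b-\pi_b$. Arbitrage-freeness now implies (3). ∎

The rest of the proof uses only Lemma 7, so it applies to both problems.

### 4.2 One gadget for all scales

**Lemma 8.** Let $h\ge1$ satisfy $2^h=O(\log n)$. From $\varphi$ one can construct in polynomial time a set $J$, a partition of $J$ into nonempty blocks $B_1,\dots,B_N$, and subsets $C_1,\dots,C_N$ of $J$ with the following properties.

**(Y′)** If $\varphi$ is satisfiable, some $X^*\subseteq J$ meets every block and is disjoint from at least half of the $C_r$.

**(N′)** Suppose $\varphi$ is unsatisfiable. Let $j\in[h]$, and let $\mathcal A\subseteq[N]$ have density at least $2^{-j}$. Then each block, apart from at most a $2^{-j}$ fraction of them, can be covered by at most $K_j$ of the sets $C_r$ with $r\in\mathcal A$.

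Here $\log K_j=O(2^{j/2})$, with an absolute constant.

*Proof.* For each $j\in[h]$, apply Lemma 4 with $\delta_j=2^{-j-2}$. Let $I^j$ be its ground set and $K_j$ its bound on the block size.

Let $N$ be the length of the longest of the $2h$ resulting lists of sets. Repeat each list cyclically to length $N$, obtaining $(B^j_e)_{e\in[N]}$ and $(C^j_r)_{r\in[N]}$. An entry of a list of length $s$ is used at most $\lceil N/s\rceil\le2N/s$ times. So this padding at most doubles the probability of any event about one list.

Define

$$
B_e=\{e\}\times B^1_e\times\dots\times B^h_e,\qquad J=\bigcup_eB_e,
$$

$$
C_r=\{(e,y_1,\dots,y_h)\in J:\ y_j\in C^j_r\text{ for some }j\}.
$$

All scales share the indices $e$ and $r$. Hence $|J|\le N\prod_jK_j=N\,2^{O(2^{h/2})}$, which is polynomial in $n$.

For (Y′), let $X^*_j$ be given by (Y) at scale $j$. Let $X^*$ consist of the elements of $J$ with $y_j\in X^*_j$ for all $j$. It meets every block. A set $C_r$ meets $X^*$ only if some $C^j_r$ meets $X^*_j$. This has probability at most $\sum_j2\delta_j\le1/2$.

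For (N′), put $X=I^j\setminus\bigcup_{r\in\mathcal A}C^j_r$. Before padding, at least a $2^{-j-1}>\delta_j$ fraction of the sets $C^j$ miss $X$. By (N), at most a $\delta_j$ fraction of the original blocks meet $X$. After padding, this fraction is at most $2\delta_j\le2^{-j}$.

If $B^j_e$ misses $X$, each of its at most $K_j$ elements lies in some $C^j_r$ with $r\in\mathcal A$. The corresponding sets $C_r$ cover $B_e$. ∎

### 4.3 Parts (a) and (b)

Put $L=2^h$ and $G=J\times[L]$. For each $(t,e,r)\in[L]\times[N]^2$, create $4^{L-t}$ identical buyers with value $4^t$ and set

$$
(B_e\times\{t\})\ \cup\ (C_r\times\{t+1,\dots,L\}).
$$

Geometric values with inverse multiplicities are standard in pricing reductions [5, 8]. Every level has total value $N^24^L$, and we divide revenue by this number.

*Satisfiable case.* The buyers with $C_r\cap X^*=\emptyset$ are separated. A witness for $(t,e,r)$ is $(x,t)$, where $x\in B_e\cap X^*$. By Lemma 7(i), revenue at least $L/2$ is achievable.

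*Unsatisfiable case.* We show that every feasible solution has revenue $O(1)$.

Let $y(t,e,r)\in[0,1]$ be the largest ratio of payment to value among the copies of $(t,e,r)$. The revenue is at most $\sum_t\mathbb E_{e,r}\,y(t,e,r)$. Define the following, with $\min\emptyset=\infty$:

- $\ell(r)$ is the least $t$ such that $y(t,e,r)>0$ for some $e$.
- $\alpha_t$ is the density of $\{r:\ell(r)\le t\}$.
- $\tau_j$ is the least $t$ such that $\alpha_t\ge2^{-j}$, for $j\in[h]$.

If $\tau_j<\infty$, apply (N′) to $\{r:\ell(r)\le\tau_j\}$. Let $F_j\subseteq[N]$ index the exceptional blocks, so $F_j$ has density at most $2^{-j}$.

Call scale $j$ *usable* for $(t,e)$ if $\tau_j\le t$ and $e\notin F_j$. Let $j(t,e)$ be the least usable scale, or $h+1$ if there is none. Put

$$
\gamma_j(t)=\mathbf 1[t\ge\tau_j]\,\min\{1,\ 3K_j2^{\tau_j-t}\}\quad(j\le h),\qquad\gamma_{h+1}(t)=1 .
$$

**Claim 1.** For all $t,e,r$,

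$$
y(t,e,r)\le\mathbf 1[\ell(r)\le t]\,\Big(3\cdot2^{\ell(r)-t}+\gamma_{j(t,e)}(t)\Big).
$$

*Proof.* If $\ell(r)>t$, both sides vanish. Otherwise write $j=j(t,e)$. If $\ell(r)=t$, or $j=h+1$, or $\tau_j=t$, the right side is at least $1$.

In the remaining case, $\ell(r)<t$ and $\tau_j<t$. One paying buyer at level $\ell(r)$ covers $C_r\times\{t+1,\dots,L\}$. Since $e\notin F_j$, at most $K_j$ paying buyers at levels at most $\tau_j$ cover $B_e\times\{t\}$. By (3),

$$
y(t,e,r)\le3\cdot2^{\ell(r)-t}+3K_j2^{\tau_j-t}.
$$

Together with $y\le1$, this proves the claim. ∎

**Claim 2.** For all $t$ and all $1\le j\le h+1$,

$$
\alpha_t\Pr_e[j(t,e)=j]\le2^{1-j}.
$$

*Proof.* This is trivial for $j=1$, so let $j\ge2$. If $\tau_{j-1}>t$, then $\alpha_t<2^{1-j}$. If $\tau_{j-1}\le t$, then $j(t,e)=j$ forces $e\in F_{j-1}$, which has probability at most $2^{1-j}$. ∎

Geometric sums give

$$
\sum_{t\ge\ell(r)}3\cdot2^{\ell(r)-t}\le6,\qquad \sum_t\gamma_j(t)\le\log_2K_j+5\quad(j\le h).
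$$

Average Claim 1 over the independent indices $e$ and $r$, sum over $t$, and apply Claim 2. The revenue is at most

$$
6+\sum_{j=1}^{h+1}2^{1-j}\sum_t\gamma_j(t)
\ \le\ 6+\sum_{j=1}^h2^{1-j}(\log_2K_j+5)+2^{-h}L .
$$

Since $\log K_j=O(2^{j/2})$ and $L=2^h$, this is bounded by an absolute constant. The gap between the two cases is therefore $\Omega(L)$.

For (a), take $L$ to be a power of two with $\log_2n\le L<2\log_2n$. Then $m\le N^24^L=n^{O(1)}$. The instance has polynomial size, and $L=\Omega(\log m)$.

For (b), take the largest power of two $L$ with $4^L\le V$. Then $L=\Omega(\log V)$. ∎

### 4.4 Part (c)

This part combines Lemma 7 with the graph-product argument of Chalermsook, Laekhanukit and Nanongkai [9].

Fix an integer $k\ge3$. Consider a graph with vertex set $U$, $|U|=n$, and independence number $\alpha$. By Zuckerman's theorem [21], it is NP-hard to distinguish $\alpha\ge n^{1-1/k}$ from $\alpha\le n^{1/k}$.

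Let both the buyers and the ground set be $U^k$, so $m=n^k$. Put

$$
S_x=\{x\}\cup\{y\in U^k:\ y_i\text{ is adjacent to }x_i\text{ for some }i\}.
$$

Order the buyers arbitrarily. Give the $s$-th buyer value $(3m^2)^{2s}$ and mass inversely proportional to her value. These numbers have polynomially many bits. Up to a common factor, the revenue is $\sum_x\pi_x/v_x$.

The $k$-th power of an independent set is separated, with each $x$ as its own witness. So revenue at least $\alpha^k$ is achievable.

For an upper bound, fix any solution. By (3), a buyer whose set is covered by earlier paying buyers contributes at most $1/m$. Every other paying buyer $x$ has some $y\in S_x$ outside the sets of all earlier paying buyers. There are two cases.

- **$y=x$.** No two such buyers are adjacent in any coordinate. Their projections to each coordinate are thus independent sets, so there are at most $\alpha^k$ of them.
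- **$y_i$ is adjacent to $x_i$ for some $i$.** Then no earlier paying buyer has $i$-th coordinate $x_i$. There are at most $kn$ such buyers.

The optimum therefore lies between $\alpha^k$ and $\alpha^k+kn+1$. The gap is at least $m^{1-2/k}/(k+2)$, which exceeds $m^{1-\varepsilon}$ when $k>2/\varepsilon$ and $n$ is large. This completes the proof of Theorem 1. ∎

### 4.5 Noisy models

Wu et al. also study models sold with Gaussian noise. Buyer $b$ has value $v_b$ for a product with a given positive definite precision matrix $\Gamma_b$. The prices must satisfy $p_b\le\sum_ak_ap_a$ whenever $\sum_ak_a\Gamma_a\succeq\Gamma_b$ with nonnegative integers $k_a$.

**Corollary 9.** Theorem 1 also holds for this problem, even with diagonal precision matrices.

*Proof.* Given a set market, put $\Gamma_b=\operatorname{diag}(\mathbf 1_{S_b})+V^{-1}\mathrm{Id}$. We check Lemma 7.

A cover of $S_b$ gives a bundle dominating $\Gamma_b$, so part (ii) holds as for query pricing.

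For part (i), use the query prices $p(S_b)$ from its proof. They all lie in $[\Lambda/V,\Lambda]$. A bundle dominating $\Gamma_b$ either covers $S_b$ or contains more than $V$ products. In either case it costs at least $p(S_b)$. ∎

## 5. Unique Coverage: proof of Theorem 3

Put $L=\lceil\log_2n\rceil$, $\delta=1/L$ and $M=2^LL^2$. Apply Lemma 4.

Draw $\chi:[M]\to[2^L]$ from a pairwise independent family of uniform hash functions of polynomial size. Put $W_t=\{a:\chi(a)\le2^t\}$. The ground set is $I\times[M]\times[L]$. For every $(t,e,a,r,\chi)$, include the set

$$
(B_e\times\{a\}\times\{t\})\ \cup\ (C_r\times W_t\times\{1,\dots,t-1\}).
$$

Call the first part its *head*. There are $m=n^{O(1)}$ sets. We divide the objective by the number of sets per level.

*Satisfiable case.* The set $X^*\times[M]\times[L]$ meets every listed set with $C_r\cap X^*=\emptyset$ exactly once. Its value is at least $(1-\delta)L=L-1$.

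*Unsatisfiable case.* Fix $X$, and draw $(B,a,C,\chi)$. Define

$$
Y_t=\{a'\in[M]:\ X\text{ meets }C\times\{a'\}\times\{1,\dots,t-1\}\},\qquad Z_t=|Y_t\cap W_t|.
$$

Given $C$, the variable $Z_t$ has mean $\mu_t=2^{t-L}|Y_t|$ and variance at most $\mu_t$. Since $Y_t\subseteq Y_{t+1}$, we have $\mu_{t+1}\ge2\mu_t$. The set at level $t$ can be met exactly once only in the following two cases.

**Case 1: $Z_t=1$.** Given $C$, this has probability at most $\mu_t$. When $\mu_t\ge2$, Chebyshev's inequality also bounds it by $\mu_t/(\mu_t-1)^2\le4/\mu_t$. By geometric growth, the total contribution over all levels is at most

$$
\sum_{\mu_t<2}\mu_t+\sum_{\mu_t\ge2}\frac4{\mu_t}\le8 .
$$

**Case 2: $Z_t=0$ and the head meets $X$.** Let $s$ be the first level whose head meets $X$ with probability greater than $2\delta$. Each earlier level contributes at most $2\delta$. If there is no such $s$, this bound holds at every level. Level $s$ itself contributes at most $1$.

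Consider the slices $X_{a'}=\{y:(y,a',s)\in X\}$. More than $\delta M$ of them meet more than a $\delta$ fraction of the blocks. By (N), $C$ misses each such slice with probability at most $\delta$. By Markov's inequality, $C$ meets at least half of them with probability at least $1-2\delta$.

In that event, every $t>s$ has $|Y_t|\ge\delta M/2$, and hence $\mu_t\ge1/\delta$. Chebyshev's inequality then gives $\Pr[Z_t=0\mid C]\le\delta$. So each level after $s$ contributes at most $3\delta$.

The value of $X$ is therefore at most $8+1+3\delta L=12$. The gap is at least $(L-1)/12=\Omega(\log m)$. ∎

## 6. What remains open

Theorem 2 determines the leading constants, but we have not determined the best constants $c$ in Theorems 1 and 3. Our hard information-selling instances have two actions and growing numbers of states and types. They are consistent with the additive approximation scheme of [20] for constantly many types and actions, and they do not settle the case of constantly many states.
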